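# Contact non-squeezing of smooth balls without spheres or fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uljarević proved that a contact homotopy sphere with a Liouville filling of large symplectic homology contains a smooth ball that no contact isotopy makes small. We show that a closed simply connected contact manifold of dimension at least five contains such a ball if and only if the complement of a point is not the standard contact Euclidean space. No filling is assumed. Such a ball also exists whenever the manifold has a non-trivial tight cover. In particular, it exists in the boundary of every Weinstein domain of dimension at least six that is not diffeomorphic to a ball.

## 1. Introduction

Contact structures are cooriented, and $M$ is a closed connected contact manifold of dimension $2n+1\ge5$. A *ball* is a smoothly embedded closed ball of codimension zero. A compact set is *squeezable* if, for every non-empty open set $O$, some compactly supported contact isotopy moves it into $O$. Thus $M$ contains a non-squeezable ball exactly when it contains balls $B_1,B_2$ such that $B_1$ cannot be contactly squeezed into $B_2$.

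### Previous results

Uljarević [U1] found a non-squeezable ball when $M$ is a homotopy sphere bounding a Liouville domain $W$ with
$$\dim SH_*(W)>\sum_j\dim H_j(W;\mathbb Z_2).$$
The contact big fiber theorem of Sun, Uljarević and Varolgunes [SUV] weakens this inequality to $SH_*(W)\neq0$. (They write out the deduction for Ustilovsky spheres in §2.1 of their paper.) This is the strongest result on balls in tight manifolds that I know of. Both arguments need a filling. Both also use that every proper compact subset of a homotopy sphere lies in a ball.

In related work, Fauteux-Chapleau and Helfer [FCH] showed that certain punctured Brieskorn spheres are exotic contact Euclidean spaces. An overtwisted manifold contains a non-squeezable ball for a simple reason: take a ball around an overtwisted disc.

### New results

Call $M$ *almost standard* if the complement of a point is contactomorphic to the standard $\mathbb R^{2n+1}$. The choice of point does not matter.

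**Theorem A.**

1. *Suppose that $M$ is simply connected. Then $M$ contains a non-squeezable ball if and only if $M$ is not almost standard.*
2. *Suppose that $M$ has a tight connected cover of degree greater than one, possibly infinite. Then $M$ contains a non-squeezable ball.*

**Corollary B.** *$M$ contains a non-squeezable ball in each of the following cases.*

- (a) *$M$ is simply connected and not homeomorphic to a sphere.*
- (b) *$M$ is simply connected and bounds a Liouville domain $W$ with $SH_*(W;\mathbb Z_2)\ne0$ or $\widetilde H^*(W;\mathbb Z_2)\neq0$.*
- (c) *$M$ bounds a Weinstein domain that is not diffeomorphic to a ball.*

Part (a) applies, for example, to every contact structure on $S^2\times S^3$. Part (b) contains the results of [U1] and [SUV] quoted above, and adds spheres whose fillings have vanishing symplectic homology. Its case $SH_*\ne0$ uses [SUV]. Theorem A(2) applies to the standard $\mathbb RP^{2n+1}$, to lens spaces and to $S^1\times S^{2n}$.

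The dimension assumption is necessary. Every ball in a tight contact 3-manifold is squeezable, because the tight contact structure on $\mathbb R^3$ is unique [E].

Two questions are not settled here. The theorem does not cover tight, non-simply-connected manifolds all of whose non-trivial connected covers are overtwisted. I also do not know whether an almost standard manifold must be the standard sphere; compare the problem of Lutz discussed in [CKS, §8].

### Method and credit

A simply connected $M$ is the union of an open cell and a *thin* set $K$, one with no coisotropic part (§3). We use $K$ twice. First, a neighbourhood of $K$ embeds in a Liouville manifold after stabilization and symplectization (§5). If all balls are squeezable, then $M$ minus a point fits into this neighbourhood, which gives a substitute for a filling. Second, spectral invariants do not see thin sets (§4). This forces $M$ to be a homology sphere. Theorem A(2) is proved separately, by surgery (§7).

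The use of contractible loops that are positive along a subset comes from [U1, U2]. The principle that non-coisotropic submanifolds are negligible appears in work of Gürel [Gü], Usher [Us] and Cant–Zhang [CZ], following Laudenbach–Sikorav and Polterovich. Lemma 7 is a version of an embedding of Guth [Gu], which builds on an idea of Polterovich; see also [PV].

## 2. Darboux charts

A *Darboux chart* is an open set contactomorphic to the whole standard $\mathbb R^{2n+1}$. Let $Z$ be the contact vector field generating the dilations $\delta_t(x,y,z)=(e^tx,e^ty,e^{2t}z)$. Contact vector fields can be cut off by cutting off their Hamiltonians. Compactly supported contact isotopies act transitively on any connected contact manifold.

**Lemma 1.** *Let $N$ be a connected contact manifold and $C\subset N$ a compact set.*

- (a) *$C$ is squeezable if and only if it lies in a Darboux chart.*
- (b) *If $C$ is squeezable and $x\in N$, there is a contact embedding $N\setminus\{x\}\to N\setminus C$ that is homotopic in $N$ to the inclusion.*
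- (c) *If $N$ is closed, $C$ is a squeezable ball and $x\notin C$, then $C$ lies in a Darboux chart that misses $x$.*
- (d) *If every compact subset of $N$ lies in a Darboux chart, then $N$ is contactomorphic to $\mathbb R^{2n+1}$.*

*Proof.* (a) In local Darboux coordinates, let $Z'$ be a cut-off of $Z$ that has small support and equals $Z$ near $0$. As $t\to\infty$, the maps $\phi^t_{Z'}\circ\delta_{-t}$ become independent of $t$ on each compact set. Their limit embeds $\mathbb R^{2n+1}$ into the support of $Z'$. So every non-empty open set contains a Darboux chart, and hence every squeezable set lies in one. Conversely, if $C$ lies in a chart, move the centre of the chart into the given open set and apply a cut-off of the flow of $-Z$.

(b) By transitivity, we may assume that $x$ is the centre of a chart containing $C$. In this chart take a contact vector field $Z'$ that vanishes on $C$ and equals $Z$ outside a large round ball. The maps $\phi_{Z'}^{-t}\circ\delta_t$ stabilize on compact subsets of $\mathbb R^{2n+1}\setminus\{0\}$. The limit is a contact embedding that misses $C$ and is the identity outside the round ball. Extend it by the identity. Linear interpolation in the chart gives the homotopy.

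(c) Take a chart $D\supset C$ and a point $y\notin D$. Move $y$ to $x$ by a contactomorphism supported in the connected set $N\setminus C$.

(d) Exhaust $N$ by compact sets $C_i$, and let $E_t$ be the image of the closed unit ball under $\delta_t$. Suppose that $j_i:\mathbb R^{2n+1}\to N$ is a contact embedding with $C_i\subset j_i(E_{t_i})$. Choose a chart $D\supset j_i(E_{t_i})\cup C_{i+1}$.

The contact disc theorem [Ge, Theorem 2.6.7] says that two contact embeddings of the standard closed ball into a connected manifold differ by an ambient contact isotopy. Applied in $D$, it gives a contactomorphism $j_{i+1}:\mathbb R^{2n+1}\to D$ equal to $j_i$ on $E_{t_i}$. Choose $t_{i+1}\ge t_i+1$ with $C_{i+1}\subset j_{i+1}(E_{t_{i+1}})$. The limit of the $j_i$ is a contactomorphism onto $N$. ∎

## 3. Thin sets

In this section $X$ is either a symplectic manifold without closed components, or a manifold with a contact form $\alpha$ and Reeb field $R$. Let $V_a$ be the Hamiltonian vector field of a function $a$, with $\alpha(V_a)=a$ in the contact case. Write $\exp(a)$ for its time-one map. In the two cases, respectively, put
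$$\{a,b\}=V_a(b),\qquad \{a,b\}=V_a(b)-R(a)\,b .$$
This bracket is skew-symmetric, and $[V_a,V_b]=V_{\{a,b\}}$. At the zeros of $a$ we have $\{ea,b\}=e\{a,b\}$ for every function $e$.

**Definition.** A closed set $K\subset X$ is *thin* if, for every non-empty $C\subset K$, there are $a,b\in C^\infty(X)$ vanishing on $C$ such that $\{a,b\}$ does not vanish identically on $C$.

Thinness does not depend on the contact form. It passes to closed subsets, and to intersections with open submanifolds. The preimage of a thin set is thin under each of the following projections, because one can lift $a$ and $b$.

- $X\times Q\to X$, with $X$ and $Q$ symplectic.
- $(X\times Q,\alpha+\mu)\to X$, with $d\mu$ symplectic on $Q$. The pullback of $a$ has vector field $V_a+R(a)Z_\mu$, where $Z_\mu$ is the Liouville field. So pullback preserves brackets.
- $SX\to X$, where $SX=(X\times(0,\infty),d(r\alpha))$ is the symplectization. Here $\{ra,rb\}=\pm r\{a,b\}$.

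**Lemma 2.** *If $M$ is simply connected, it contains a thin set $K$ such that $M\setminus K$ is diffeomorphic to $\mathbb R^{2n+1}$.*

*Proof.* Since $\dim M\ge5$, there is a Morse function with one critical point of index $0$ and none of index $1$ [Mi, Theorem 8.1]. The ascending manifold of the minimum is diffeomorphic to $\mathbb R^{2n+1}$. Its complement $K_0$ is a finite union of submanifolds of codimension at least two. So $K_0$ is a countable union of compact sets $A_i$, each contained in the zero set of a submersion $\pi_i:O_i\to\mathbb R^2$ with $O_i\subset M$ open.

Put $k=2n+1$ and $\operatorname{ad}_a=\{a,\cdot\}$. Let $\mathcal B_1\subset J^k(M,\mathbb R^2)$ consist of the jets of pairs $(a,b)$ at points $x$ where
$$V_a(x)\ne0,\qquad (\operatorname{ad}_a^jb)(x)=0\quad(0\le j\le k).$$
The function $\operatorname{ad}_a^jb$ equals $V_a^jb$ plus a combination of the $V_a^ib$ with $i<j$. For fixed $a$ with $V_a(x)\neq0$, these are therefore $k+1$ independent linear conditions on the jet of $b$. So $\mathcal B_1$ is a submanifold of codimension $k+1>\dim M$. Define $\mathcal B_2$ by exchanging $a$ and $b$.

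Composition with $\pi_i$ is a submersion $J^k(M,O_i)\to J^k(M,\mathbb R^2)$. By Thom's transversality theorem, there is a diffeomorphism $g$ of $M$ such that the $k$-jets of all the maps $\pi_i\circ g$ avoid $\mathcal B_1\cup\mathcal B_2$. Put $K=g^{-1}(K_0)$.

Suppose that $K$ is not thin. Then there is a non-empty $C\subset K$, which we may take to be closed, such that the functions vanishing on $C$ are closed under the bracket. By Baire's theorem, there are $i$ and an open set $O\subset g^{-1}(O_i)$ with $\emptyset\ne C\cap O\subset g^{-1}(A_i)$. By cutting off, the functions on $O$ vanishing on $C\cap O$ are also closed under the bracket.

Write $\pi_i\circ g=(a,b)$ and take $x\in C\cap O$. All $\operatorname{ad}_a^jb$ and $\operatorname{ad}_b^ja$ vanish at $x$. Since $da$ and $db$ are independent, one of them is non-zero on the contact hyperplane at $x$. Hence $V_a(x)\neq0$ or $V_b(x)\ne0$, and the jet of $(a,b)$ lies in $\mathcal B_1\cup\mathcal B_2$. This is a contradiction. ∎

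A *loop* will mean a smooth family $\psi_t$, $t\in\mathbb R/\mathbb Z$, of Hamiltonian diffeomorphisms or contactomorphisms with $\psi_0=\mathrm{id}$. We require it to be contractible through such families, all supported in one compact set. The *generator* of a compactly supported path $\psi_t$ is the compactly supported function $F_t$ with
$$\partial_t\psi_t=d\psi_t(V_{F_t}).$$
For a contactomorphism $\phi$ write $\phi^*\alpha=\kappa_\phi\alpha$. In the symplectic case put $\kappa_\phi=1$. Let $\phi^\#a=(a\circ\phi)/\kappa_\phi$, so that $\phi^*V_a=V_{\phi^\#a}$. If $\theta_t$ has generator $\Theta_t$, then
$$\psi_t\circ\theta_t\quad\text{has generator}\quad\theta_t^\#F_t+\Theta_t.\tag{1}$$

**Lemma 3.** *Let $K\subset X$ be thin, $u\in C_c^\infty(X)$ and $\varepsilon>0$. Fix a Riemannian distance $d$. There is a loop $\psi_t$, with generator $F_t$, such that for all $t$:*

- (i) *$d(\psi_t(x),x)<\varepsilon$ and $|\kappa_{\psi_t}(x)-1|<\varepsilon$ for all $x\in X$;*
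- (ii) *$|F_t-u|<\varepsilon$ on $K$.*

*Proof.* Call a loop *admissible* if it satisfies (i). Its *bad set* is the compact set $\{x:\max_t|F_t(x)-u(x)|\ge\varepsilon\}$. Suppose that $K$ meets the bad set of every admissible loop. By compactness of the bad sets and Zorn's lemma, there is a minimal closed set $C\subset K$ with the same property. It is non-empty, since the constant loop is admissible.

Choose compactly supported $a,b$ vanishing on $C$ with $\{a,b\}|_C\not\equiv0$. By minimality, there is an admissible loop $\psi_t$ whose bad set $E$ misses the zeros of $\{a,b\}$ in $C$. Let $F_t$ be its generator. Choose $\chi:X\to[0,1]$ equal to $1$ on $C\cap E$ and compactly supported where $\{a,b\}\ne0$. Put $e_t=\chi\cdot(u-F_t)/\{a,b\}$. Then
$$\max_{t,\;x\in C}\big|F_t+e_t\{a,b\}-u\big|=\max_{t,\;x\in C}(1-\chi)|F_t-u|<\varepsilon.\tag{2}$$

For large $\Lambda\in2\pi\mathbb N$ put
$$G_t=\sqrt{2/\Lambda}\,\big(e_t\,a\cos\Lambda t+b\sin\Lambda t\big),\qquad \theta_t=\exp(G_0)^{-1}\circ\exp(G_t).$$
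Then $\theta_t$ is a loop; replacing $G$ by $sG$ contracts it. In every $C^j(X)$-norm, uniformly in $t$, we have $G_t=O(\Lambda^{-1/2})$ and $\dot G_t=O(\Lambda^{1/2})$. In particular $\theta_t\to\mathrm{id}$ in $C^\infty$, with supports in a fixed compact set.

Recall that $\frac{d}{ds}\exp(sG)^\#f=\exp(sG)^\#\{G,f\}$. By variation of constants and Taylor's formula, the generator of $\theta_t$ is
$$\Theta_t=\int_0^1\exp(sG_t)^\#\dot G_t\,ds=\dot G_t+\tfrac12\{G_t,\dot G_t\}+O(\Lambda^{-1/2}).$$
On $C$ we have $\dot G_t=0$ and
$$\tfrac12\{G_t,\dot G_t\}=\{e_ta,b\}+O(\Lambda^{-1})=e_t\{a,b\}+O(\Lambda^{-1}).$$
By (1), the generator of $\psi_t\circ\theta_t$ converges uniformly on $C$ to $F_t+e_t\{a,b\}$. For large $\Lambda$ this loop is admissible, and by (2) its bad set misses $C$. This contradicts the choice of $C$. ∎

## 4. Spectral invariants do not see thin sets

Let $\widehat W$ be the completion of a connected Liouville domain, and let $\mathbb F$ be a field. Floer theory assigns a spectral invariant $c(\beta,H)\in\mathbb R$ to each non-zero $\beta\in H^*(\widehat W;\mathbb F)$ and each compactly supported Hamiltonian $H_t$ [Sc, FS, Ma]. We choose signs so that a critical point $x$ of an autonomous $H$ has action $H(x)$. We use four standard properties.

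- **(S1)** $c(\beta,H)-c(\beta,G)\le\int_0^1\max(H_t-G_t)\,dt$.
- **(S2)** $c(\beta,H)$ is the action of a contractible 1-periodic orbit of $H$.
- **(S3)** $c(\beta,H)$ depends only on the homotopy class, with fixed endpoints, of the compactly supported Hamiltonian isotopy of $H$.
- **(S4)** If $H$ is autonomous and $s>0$ is small, then $c(\beta,sH)=s\,\ell(\beta,H)$, where $\ell(\beta,H)=\inf\{\tau:\beta|_{\{H>\tau\}}=0\}$.

These are often stated over $\mathbb Z_2$. With coherent orientations [FH], the same construction gives them over any field.

Call an autonomous $H$ *slow* if it has no non-constant periodic orbit of period at most $1$. For slow $H$, the function $s\mapsto c(\beta,sH)/s$ is continuous on $(0,1]$ and takes values among the critical values of $H$. By Sard's theorem it is constant. So
$$c(\beta,H)=\ell(\beta,H)\quad\text{for slow }H.\tag{3}$$
A vector field on Euclidean space with Lipschitz constant less than $2\pi$ has no non-constant orbit of period at most $1$ [Y]. Embedding $\widehat W$ in Euclidean space, we see that small multiples of any compactly supported function are slow.

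**Proposition 4.** *Let $\Omega\subset\widehat W$ be open and let $K$ be thin in $\Omega$. Suppose that every compact subset of $\Omega\setminus K$ lies in an open subset of $\widehat W$ symplectomorphic to the whole standard symplectic Euclidean space. Let $\beta\ne0$ have positive degree. Then*

1. *$c(\beta,H)\le0$ for every $H\in C_c^\infty(\Omega)$;*
2. *$\beta|_\Omega=0$.*

*Proof.* (1) Fix $\varepsilon>0$. Apply Lemma 3 in $\Omega$ with $u=H$ and a sufficiently small tolerance. This gives a loop $\psi_t$ whose generator satisfies $F_t>H\circ\psi_t-\varepsilon$ on $K$. Extend the loop by the identity to $\widehat W$. The set
$$C=\{x: F_t(x)\le H(\psi_t(x))-\varepsilon\text{ for some }t\}$$
is a compact subset of $\Omega\setminus K$. So it lies in a symplectic copy of Euclidean space.

On that copy, take a compactly supported $G_0\ge0$ that equals a constant $A\ge\max H-\min F$ near the origin. Put $G(w)=G_0(w/\rho)$. For large $\rho$ we have $G=A$ on $C$, and $G$ is slow because its Hessian is small. Extend $G$ by zero. It is non-negative and supported in a ball, on which $\beta$ vanishes. So $c(\beta,G)=0$ by (3).

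The isotopy $\psi_t\circ\exp(tG)$ has Hamiltonian $L_t=(F_t+G)\circ\psi_t^{-1}$. By the choice of $C$ and $A$, we have $L_t\ge H-\varepsilon$ everywhere. By (S1) and (S3),
$$c(\beta,H)\le c(\beta,L)+\varepsilon=c(\beta,G)+\varepsilon=\varepsilon.$$

(2) Otherwise $\beta$ pairs non-trivially with a cycle in $\Omega$. Choose a slow $H\in C_c^\infty(\Omega)$ that is positive on this cycle. Then $c(\beta,H)>0$ by (3), contradicting part (1). ∎

## 5. Neighbourhoods of thin sets embed stably

The next result replaces the filling. It holds for every $M$, including overtwisted ones.

**Theorem 5.** *Let $K\subset M$ be thin. There are an open set $U\supset K$, an integer $m$, a completed Liouville domain $\widehat W$ with a homotopy equivalence $\pi:\widehat W\to M$, and a codimension-zero symplectic embedding*
$$SU\times\mathbb R^{2m}\hookrightarrow\widehat W$$
*whose composition with $\pi$ is homotopic to the projection onto $U\subset M$.*

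The main step turns an immersion into an embedding.

**Lemma 6.** *Let $\iota:(X,\alpha)\to(Y,\alpha_Y)$ be a contact immersion of codimension zero, and let $K\subset X$ be compact and thin. There are an open set $U\supset K$, an integer $l\ge1$, a number $\eta>0$ and a contact embedding*
$$\big(U\times\mathbb R^l\times(-\eta,\eta)^l,\ \alpha+p\,dq\big)\hookrightarrow\big(Y\times\mathbb R^{2l},\ \alpha_Y+p\,dq\big)$$
*whose $Y$-component is homotopic to $(x,q,p)\mapsto\iota(x)$.*

*Proof.* We may assume $\alpha=\iota^*\alpha_Y$. Indeed, over a relatively compact $U$, rescaling $\alpha$ is compensated by rescaling $p$ and decreasing $\eta$.

Choose $\delta>0$ such that $\iota$ is injective on the $2\delta$-ball about each point of $K$. Choose a compactly supported $u:X\to\mathbb R^l$ that is injective on $K$. Scale it so that, in the maximum norm, $|u(x)-u(x')|>2$ whenever $x,x'\in K$ and $d(x,x')\ge\delta$.

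Apply Lemma 3 to $u_1,\dots,u_l$ in turn, obtaining loops $\psi^i$ with generators $F^i$. For $q\in T^l=\mathbb R^l/\mathbb Z^l$ put
$$\Psi_q=\psi^1_{q_1}\circ\dots\circ\psi^l_{q_l},\qquad\kappa(x,q)=\kappa_{\Psi_q}(x).$$
By (1), the generator of $\Psi$ in the direction $q_i$ is
$$F_i=(\psi^{i+1}_{q_{i+1}}\circ\dots\circ\psi^l_{q_l})^\#F^i_{q_i}.$$
Choose each tolerance sufficiently small in terms of $u$, $\delta$ and the earlier loops. Then $F=(F_1,\dots,F_l)$ satisfies
$$|\kappa F-u|<1\quad\text{and}\quad d(\Psi_q(x),x)<\delta\qquad\text{on }K\times T^l.$$

The map $(x,q)\mapsto\Psi_q(x)$ pulls $\alpha$ back to $\kappa(\alpha+F\,dq)$. Therefore
$$\Phi:X\times T^*T^l\to Y\times T^*T^l,\qquad\Phi(x,q,p)=\big(\iota(\Psi_q(x)),\,q,\,\kappa\cdot(p-F)\big)$$
pulls $\alpha_Y+p\,dq$ back to $\kappa(\alpha+p\,dq)$. It is a local contactomorphism.

We claim that $\Phi$ is injective on $K\times T^l\times\{0\}$. Suppose that $\Phi(x,q,0)=\Phi(x',q,0)$. The last component gives $|u(x)-u(x')|<2$, so $d(x,x')<\delta$. Then $\Psi_q(x)$ and $\Psi_q(x')$ lie in the $2\delta$-ball about $x$ and have the same image under $\iota$. Hence $x=x'$.

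A local diffeomorphism that is injective on a compact set is injective near it. So $\Phi$ embeds some $U\times T^l\times(-\eta,\eta)^l$. Since $\Phi$ preserves $q$, the same formula with $q\in\mathbb R^l$ is also an embedding. Contracting $q$ to $0$ gives the homotopy. ∎

Every open strip $\mathbb R\times I$, including a half-plane, is symplectomorphic to $\mathbb R^2$. Use $(q,p)\mapsto(q/f'(p),f(p))$ for a diffeomorphism $f:I\to\mathbb R$.

**Lemma 7** (after Guth). *Let $\Sigma$ be a compact genus-one surface with one boundary component and any area form. Then $\mathbb R^4$ embeds symplectically in $\operatorname{int}\Sigma\times\mathbb R^2$.*

*Proof.* Choose $\sigma:\mathbb R\to\mathbb R$ with $\sigma(\theta+1)=\sigma(\theta)+1$ and $\sigma'=0$ near $\mathbb Z$. On $\mathbb R\times(\frac14,\frac34)\times\mathbb R\times(0,1)\cong\mathbb R^4$ consider
$$(\theta,\rho,q,p)\mapsto\big(\theta,\ \rho+\sigma'(\theta)q,\ q,\ p+\sigma(\theta)\big)\in T^2\times\mathbb R^2 .$$
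This map preserves $d\theta\wedge d\rho+dq\wedge dp$. If two points have the same image, then $p-p'=\theta'-\theta$ is an integer, hence zero. It follows that the map is injective. Its $T^2$-component misses a small closed disc about $(0,0)$. By Moser's theorem, the complement of that disc is symplectomorphic to $\operatorname{int}\Sigma$ after a constant rescaling. Such a rescaling does not change the symplectomorphism types of $\mathbb R^2$ and $\mathbb R^4$. ∎

*Proof of Theorem 5.* Fix a contact form $\alpha$ on $M$. Let $\lambda_0$ denote the radial Liouville form on any symplectic vector space.

**Step 1: the target.** The map $x\mapsto(\alpha_x,0)$ is a contact embedding $M\to(T^*M\times\mathbb R,\lambda_{\rm can}+dz)$. Choose a Hermitian bundle $E\to M$ whose sum with the symplectic normal bundle of this embedding is trivial, of complex rank $k$. A unitary connection defines the 1-form $\lambda_E=\frac12\omega_E(v,\nabla v)$ on $E$. Let $P$ be the total space of $T^*M\oplus E$, with the form $\lambda_P=\lambda_{\rm can}+\lambda_E$.

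The form $d\lambda_P$ is non-degenerate along $T^*M\oplus0$. The fibrewise flow $(p,v)\mapsto(e^tp,e^{t/2}v)$ multiplies $\lambda_P$ by $e^t$, so $d\lambda_P$ is non-degenerate everywhere. The generator of this flow is annihilated by $\lambda_P$, so it is the Liouville field. Thus $P$ is the completion of its unit disc bundle.

The contact submanifold $M\subset P\times\mathbb R$ has trivial symplectic normal bundle. The contact neighbourhood theorem [Ge, Theorem 2.5.15] extends its inclusion to a codimension-zero contact embedding
$$(M\times\Delta^k,\alpha+\lambda_0)\hookrightarrow P\times\mathbb R,\tag{4}$$
where $\Delta\subset\mathbb R^2$ is a small open disc.

**Step 2: an immersion.** Let $g:\Sigma\to\Delta$ be an immersion of the one-holed torus, and give $\Sigma$ the area form $g^*d\lambda_0$. The boundary is connected and $\int_{\partial\Sigma}g^*\lambda_0>0$. So there is a function $f$ such that $\lambda=g^*\lambda_0+df$ is positive on $\partial\Sigma$. Then $(\Sigma,\lambda)$ is a Liouville domain.

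Let $R^t$ be the Reeb flow of $\alpha$. The map
$$(x,w_1,\dots,w_k)\mapsto\big(R^{\sum f(w_i)}(x),g(w_1),\dots,g(w_k)\big)$$
pulls $\alpha+\lambda_0$ back to $\alpha+\sum\lambda_i$, where $\lambda_i$ is $\lambda$ on the $i$-th factor. Composing with (4) gives a codimension-zero contact immersion $M\times\Sigma^k\to P\times\mathbb R$. It extends when $\Sigma$ is enlarged by a small open collar.

Apply Lemma 6 to the compact thin set $K\times\Sigma^k$. We obtain an open set $U\supset K$ and a contact embedding
$$(U\times Q,\alpha+\mu)\hookrightarrow P\times\mathbb R\times\mathbb R^{2l},\tag{5}$$
where
$$Q=(\operatorname{int}\Sigma)^k\times\mathbb R^l\times(-\eta,\eta)^l,\qquad\mu=\textstyle\sum\lambda_i+p\,dq.$$

**Step 3: enlarging the fibre.** Put $m=k+l$. Applying Lemma 7 $k$ times gives a symplectic embedding $j:\mathbb R^{2m}\to Q$. Write $j^*\mu=\lambda_0-d\varphi$.

Choose a smooth $h:M\to[0,1]$ with $\{h>0\}=U$. The field $V_h$ vanishes outside $U$. On $U$ it is the Reeb field of $\alpha'=\alpha/h$. So the Reeb flow $R'^{\,t}$ of $(U,\alpha')$ is complete, and
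$$(U\times\mathbb R^{2m},\alpha'+\lambda_0)\to(U\times Q,\alpha'+\mu),\qquad(x,w)\mapsto\big(R'^{\,\varphi(w)}(x),j(w)\big)\tag{6}$$
is an embedding that preserves the contact forms.

The Liouville flow $Z_\mu^t$ of $Q$ exists for all $t\le0$. The embedding
$$U\times Q\to U\times Q,\qquad(x,y)\mapsto\big(x,Z_\mu^{\log h(x)}(y)\big)\tag{7}$$
pulls $\alpha+\mu$ back to $\alpha+h\mu=h(\alpha'+\mu)$. Composing (6), (7) and (5) gives a codimension-zero contact embedding
$$U\times\mathbb R^{2m}\hookrightarrow\mathbb R\times P\times\mathbb R^{2l}.$$
At each stage, the induced map to $M$ is homotopic to the projection.

**Step 4: symplectization.** If $X$ is contact and $Q'$ has a complete Liouville flow $Z^t$, then $(x,r,y)\mapsto(x,r,Z^{\log r}y)$ identifies $S(X\times Q')$ with $SX\times Q'$. Also, $S\mathbb R$ is a half-plane. Symplectizing the last embedding therefore gives
$$SU\times\mathbb R^{2m}\hookrightarrow\widehat W:=P\times\mathbb R^{2l+2}.$$
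Take $\pi$ to be the bundle projection. ∎

## 6. Proof of Theorem A(1)

If $M$ is almost standard, every proper compact subset lies in a Darboux chart, and so is squeezable.

Conversely, let $M$ be simply connected and suppose that every ball is squeezable. Take $K$ from Lemma 2 and a point $x\in K$. Take $U$, $m$ and $\widehat W$ from Theorem 5. Every compact subset of $M\setminus K$ lies in a ball in $M\setminus K$. By Lemma 1(c):

$(*)$ Every compact subset of $M\setminus K$ lies in a Darboux chart $D\subset M\setminus\{x\}$.

In particular $M\setminus U$ is squeezable. Lemma 1(b) gives a contact embedding $M\setminus\{x\}\to U$ homotopic in $M$ to the inclusion. We may therefore regard
$$\Omega=S(M\setminus\{x\})\times\mathbb R^{2m}$$
as an open subset of $\widehat W$. The restriction $H^*(\widehat W)\to H^*(\Omega)$ is then identified with $H^*(M)\to H^*(M\setminus\{x\})$.

The set $K'=S(K\setminus\{x\})\times\mathbb R^{2m}$ is thin in $\Omega$. By $(*)$, each compact subset of $\Omega\setminus K'$ lies in $SD\times\mathbb R^{2m}$ for some Darboux chart $D\subset M\setminus\{x\}$. In coordinates on $D$ we have $r(dz+p\,dq)=r\,dz+(rp)\,dq$. So $SD$ is the product of a half-plane and $\mathbb R^{2n}$, and $SD\times\mathbb R^{2m}$ is symplectomorphic to Euclidean space.

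By Proposition 4(2), the map $H^d(M;\mathbb F)\to H^d(M\setminus\{x\};\mathbb F)$ vanishes for every $d>0$ and every field $\mathbb F$. This map is injective for $d\le2n$. Hence $M$ is an integral homology sphere.

Since $M$ is simply connected, $M\setminus\{x\}$ is contractible. It is also simply connected at infinity and has dimension at least five. By Stallings' theorem [St], it is diffeomorphic to $\mathbb R^{2n+1}$. So each of its compact subsets lies in a ball missing $x$, and by Lemma 1(c) in a Darboux chart missing $x$. By Lemma 1(d), $M$ is almost standard. ∎

## 7. Proof of Theorem A(2)

Tightness and overtwistedness are meant in the sense of [BEM].

**Lemma 8.** *For $n\ge2$ there are disjoint balls $B,B'\subset\mathbb R^{2n+1}$ with the following property. Let $j:\mathbb R^{2n+1}\to N$ be a contact embedding into a connected contact manifold of the same dimension. If $j(B')$ lies in a Darboux chart disjoint from $j(B)$, then $N$ is overtwisted.*

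*Proof.* **The model.** Let $S_\pm$ be the contact open book with page $D^*S^n$ and monodromy $\tau^{\pm1}$, where $\tau$ is the Dehn twist. These are the positive and negative stabilizations of the trivial open book of the standard sphere. Both are diffeomorphic to $S^{2n+1}$. The sphere $S_+$ is standard, and $S_-$ is overtwisted [CMP, Theorem 1.1].

Let $L\subset S_-$ be the Legendrian zero section of the page along which the monodromy is applied. The Dehn twist can be supported arbitrarily close to the zero section, so the two open books agree away from a small neighbourhood of $L$. Identify a larger neighbourhood of $L$ with a neighbourhood of the zero section in $J^1S^n$. We obtain a closed round disc bundle $\nu$ about $L$ such that a neighbourhood of $A=S_-\setminus\operatorname{int}\nu$ is identified with an open subset of $S_+$ as a contact manifold. Put $\nu_+=S_+\setminus\operatorname{int}A$.

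**A push-off with linking number zero.** Let $f:S^n\to\mathbb R$ be a $C^1$-small Morse function with $0$ as a regular value. Its 1-jet graph $L_f\subset\operatorname{int}\nu$ is disjoint from $L$. Add an increasing constant to $f$ until it becomes positive. The graph crosses $L$ once for each critical point with $f<0$, with sign $(-1)^{\rm index}$ up to a common sign. Therefore
$$\operatorname{lk}(L,L_f)=\ell_0\pm\chi(\{f\le0\}),$$
where $\ell_0$ does not depend on $f$. Since $n\ge2$, thickenings of graphs in $S^n$ realize every Euler characteristic. Choose $f$ with $\operatorname{lk}(L,L_f)=0$.

Let $T$ be translation by the 1-jet of $f$, cut off to a contactomorphism supported in $\nu$ with $T(L)=L_f$. For small $s>0$, it moves the smaller disc bundle $s\nu$ off itself. Cutting off the fibrewise contraction gives a contactomorphism $\sigma$, isotopic to the identity and supported near $\nu$, that fixes $L$ and maps $\nu$ onto $s\nu$. Then $\phi=\sigma^{-1}T\sigma$ is supported near $\nu$, and
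$$\phi(\nu)\cap\nu=\emptyset,\qquad\operatorname{lk}(L,\phi(L))=0 .$$

**The balls.** For $n\geq2$, two disjoint $n$-spheres in $S^{2n+1}$ with linking number zero form a smoothly trivial link [H]. So the tubular neighbourhood $\phi(\nu)$ lies in a ball $B'\subset S_-\setminus\nu=\operatorname{int}A$. The set $S_+\setminus B'$ is diffeomorphic to $\mathbb R^{2n+1}$, so it contains a ball $B\supset\nu_+$.

Fix a point $\infty\in\operatorname{int}A$ outside the support of $\phi$. After applying a diffeomorphism supported in the connected set $\operatorname{int}A\setminus\phi(\nu)$ to both balls, we may assume that they miss $\infty$. Identify $S_+\setminus\{\infty\}$ with the standard $\mathbb R^{2n+1}$.

**The property.** Given $j$, form a connected contact manifold $N_-$ by replacing $j(\nu_+)$ with $\nu$. It contains $S_-\setminus\{\infty\}$, so it is overtwisted. The map $\phi$ extends by the identity to $N_-$.

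A Darboux chart $D'\supset j(B')$ disjoint from $j(B)$ is also a chart in $N_-$, and it contains $\phi(\nu)$. So $\nu$ lies in the chart $\phi^{-1}(D')$. By Lemma 1(a), a contact isotopy of $N_-$ moves $\nu$ off an overtwisted disc. Thus $N_-\setminus\nu=N\setminus j(\nu_+)$ is overtwisted. ∎

Now let $N\to M$ be a tight connected cover of degree greater than one. Take a contact embedding $j_0:\mathbb R^{2n+1}\to M$ and two distinct lifts $j,j'$. Join the boundaries of $j_0(B')$ and $j_0(B)$ by an embedded arc outside these balls. Choose its homotopy class so that the lift starting on $j(B')$ ends on $j'(B)$. The two balls and a thin tube around the arc form a ball $B_1\subset M$, after smoothing.

Suppose that $B_1$ lies in a Darboux chart $D$. Since $D$ is simply connected, it lifts to a chart $D'\supset j(B')$. This lift contains $j'(B)$ and projects injectively, so it is disjoint from $j(B)$. By Lemma 8, $N$ is overtwisted, which is a contradiction. So $B_1$ is not squeezable. ∎

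## 8. Proof of Corollary B

**(a)** An almost standard manifold is the one-point compactification of $\mathbb R^{2n+1}$, so it is homeomorphic to a sphere. Apply Theorem A(1).

**(b)** Use $\mathbb Z_2$ coefficients. By Theorem A(1), it suffices to show that if $M=\partial W$ is almost standard, then $SH_*(W)=0$ and $\widetilde H^*(W)=0$.

If $SH_*(W)\ne0$, then every smooth function on $M$ invariant under some Reeb flow has a fibre that no contact isotopy displaces [SUV, Corollary 1.10]. A non-constant such function exists. Take a contact form equal to $d\theta+\lambda_0$ on a neighbourhood $S^1\times B^{2n}$ of a transverse circle, and take a bump function on $B^{2n}$. Its fibres are proper compact subsets, so each can be squeezed into its own complement. Hence $SH_*(W)=0$.

We now use two more facts about spectral invariants, both recalled in [Ma].

- The triangle inequality gives $c(\beta,H+G)\le c(\beta,H)+c(1,G)$ for Poisson-commuting autonomous $H$ and $G$.
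- If $SH_*(W)=0$, there is a constant $c_0$ such that $c(1,G)\le c_0$ for all $G$ supported in $\operatorname{int}W$. This is due to Benedetti and Kang [BK].

For $0<s<1$, let $W_s$ be the image of $W$ under the time-$\log s$ Liouville flow. By rescaling, $c(1,G)\le sc_0$ for $G$ supported in $\operatorname{int}W_s$.

Suppose that $\beta\in H^*(W)$ is non-zero and of positive degree. Let $\Omega=SM\subset\widehat W$, the complement of the skeleton. A point of $M$ is thin, so the ray over it is thin in $\Omega$. The complement of this ray is $S\mathbb R^{2n+1}\cong\mathbb R^{2n+2}$. So Proposition 4 applies.

Choose a slow compactly supported $H$ equal to a constant $\delta>0$ on $W$. Choose $G$ supported in $\operatorname{int}W_s$ and equal to $\delta$ near the skeleton. Then $H-G\in C_c^\infty(\Omega)$, and it commutes with $G$. By (3) and Proposition 4(1),
$$\delta\le c(\beta,H)\le c(\beta,H-G)+c(1,G)\le sc_0 .$$
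This fails for small $s$. So $\widetilde H^*(W)=0$.

**(c)** Let $M=\partial W$ with $W$ Weinstein. Then $W$ is obtained from a collar of $M$ by attaching handles of index at least $n+1\ge3$. So $\pi_1(M)\cong\pi_1(W)$, and the universal cover of $M$ is $\partial\widetilde W$.

This cover is tight. To see this, lift a Weinstein handle decomposition of $W$ to $\widetilde W$. Given a compact set $C\subset\partial\widetilde W$, take the lifted handles that meet a compact neighbourhood of $C$. Add all earlier handles that they meet, and repeat. There are finitely many stages of attachment, and each handle meets finitely many others, so the resulting collection is finite. Its union is a Weinstein domain whose boundary contains a neighbourhood of $C$ in $\partial\widetilde W$. Fillable manifolds are tight [N, BEM], so $C$ is not an overtwisted disc.

If $\pi_1(M)\ne1$, Theorem A(2) now applies. Otherwise, suppose that all balls are squeezable. By (a) and (b), $M$ is a homotopy sphere and $\widetilde H^*(W;\mathbb Z_2)=0$. The domain $W$ has the homotopy type of an $(n+1)$-complex. By Lefschetz duality, its reduced integral homology is free and concentrated in degree $n+1$, so it vanishes. Thus $W$ is contractible, with simply connected boundary and dimension at least six. By the h-cobordism theorem [Mi], it is diffeomorphic to a ball. ∎

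## References

[BEM] M. S. Borman, Y. Eliashberg, E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015).

[BK] G. Benedetti, J. Kang, *Relative Hofer–Zehnder capacity and positive symplectic homology*, J. Fixed Point Theory Appl. 24 (2022).

[CKS] Y. Chekanov, O. van Koert, F. Schlenk, *Minimal atlases of closed contact manifolds*, arXiv:0807.3047.

[CMP] R. Casals, E. Murphy, F. Presas, *Geometric criteria for overtwistedness*, J. Amer. Math. Soc. 32 (2019).

[CZ] D. Cant, J. Zhang, *On the spectral capacity of submanifolds*, arXiv:2409.14142.

[E] Y. Eliashberg, *Classification of contact structures on $\mathbb R^3$*, Int. Math. Res. Not. (1993).

[FCH] F.-S. Fauteux-Chapleau, J. Helfer, *Exotic tight contact structures on $\mathbb R^n$*, arXiv:2111.07590.

[FH] A. Floer, H. Hofer, *Coherent orientations for periodic orbit problems in symplectic geometry*, Math. Z. 212 (1993).

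[FS] U. Frauenfelder, F. Schlenk, *Hamiltonian dynamics on convex symplectic manifolds*, Israel J. Math. 159 (2007).

[Ge] H. Geiges, *An Introduction to Contact Topology*, Cambridge University Press, 2008.

[Gu] L. Guth, *Symplectic embeddings of polydisks*, Invent. Math. 172 (2008).

[Gü] B. Gürel, *Totally non-coisotropic displacement and its applications to Hamiltonian dynamics*, Commun. Contemp. Math. 10 (2008).

[H] A. Haefliger, *Differentiable links*, Topology 1 (1962).

[Ma] P.-A. Mailhot, *The spectral diameter of a Liouville domain*, arXiv:2205.04618.

[Mi] J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton University Press, 1965.

[N] K. Niederkrüger, *The plastikstufe – a generalization of the overtwisted disk to higher dimensions*, Algebr. Geom. Topol. 6 (2006).

[PV] Á. Pelayo, S. Vũ Ngọc, *Hofer's question on intermediate symplectic capacities*, Proc. London Math. Soc. 110 (2015).

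[Sc] M. Schwarz, *On the action spectrum for closed symplectically aspherical manifolds*, Pacific J. Math. 193 (2000).

[St] J. Stallings, *The piecewise-linear structure of Euclidean space*, Proc. Cambridge Philos. Soc. 58 (1962).

[SUV] Y. Sun, I. Uljarević, U. Varolgunes, *Contact big fiber theorems*, arXiv:2503.04277.

[U1] I. Uljarević, *Selective symplectic homology with applications to contact non-squeezing*, arXiv:2205.14771.

[U2] I. Uljarević, *A note on somewhere positive loops of contactomorphisms*, arXiv:2601.07714.

[Us] M. Usher, *Submanifolds and the Hofer norm*, J. Eur. Math. Soc. 16 (2014).

[Y] J. Yorke, *Periods of periodic solutions and the Lipschitz constant*, Proc. Amer. Math. Soc. 22 (1969).
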